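\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathbb A}
\newcommand{\K}{\mathcal K}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\PP}{\mathbb P}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\head}[1]{\vspace{0.15in}\noindent{\bf #1}}
\begin{document}

\title{Finite Time Blowup of the 3D Axi-symmetric Navier-Stokes Equations with Inviscid Swirl}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the 3D axisymmetric Navier-Stokes equations with viscosity in the radial and axial momentum equations but not in the swirl equation. This system keeps the exact nonlinearity, the scaling, the energy identity and the maximum principle for the circulation. Its planar counterpart, the viscous Boussinesq system without heat diffusion, is globally regular. We prove that the axisymmetric system has solutions whose velocity becomes unbounded in finite time. There is no force and no boundary. The initial velocity is a compactly supported pure swirl which is H\"older continuous, smooth except at one point, and arbitrarily small. The proof is built around an explicit solution of a 1D model for the strain. It also gives finite time blowup, from data of the same kind, for the 3D viscous MHD equations without resistivity.
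\end{abstract}

\section{Introduction.}

It is not known whether a smooth axisymmetric solution of the unforced 3D Navier-Stokes equations with finite energy can become singular. Without swirl it cannot \cite{Lad,UY}. With swirl, the theory rests on the energy identity, the maximum principle for the circulation $\Gamma=ru^\theta$, and viscosity. Hou and Li \cite{HL08} drew attention to convection as a further stabilizing effect. They found an exact 1D reduction of the equations in which convection cancels part of the vortex stretching and rules out blowup. They also recalled that, away from the axis, the equations resemble the 2D Boussinesq system. There $\Gamma^2$ plays the part of the density, and solutions stay smooth when viscosity acts on the velocity alone \cite{Chae,HL05}. One may therefore ask whether convection, together with the viscosity of the meridional flow, already prevents singularities in three dimensions.

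In this paper we show that it does not, at least for H\"older continuous data. Write the velocity as $b+ve_\theta$, where $b=b^re_r+b^ze_z$. We consider, in $\R^3$,
\begin{align}
&b_t+b\cdot\nabla b+\nabla p=\Delta b+\sigma\frac{v^2}{r}e_r,\qquad \dv b=0,\label{eq-b}\\
&(r^\sigma v)_t+b\cdot\nabla(r^\sigma v)=0,\label{eq-v}
\end{align}
with $\sigma=\pm1$. For $\sigma=1$ these are the axisymmetric Navier-Stokes equations with the diffusion of the swirl removed. For $\sigma=-1$ they are the viscous, non-resistive MHD equations for the velocity $b$ and the magnetic field $ve_\theta$.

Our main result is Theorem 4. For either sign, there is $\beta>0$ and there are arbitrarily small, compactly supported data $v_0e_\theta\in C^\beta\cap H^1$, smooth away from the origin, with the following property. The unique solution starting from $b=0$ and $v=v_0$ exists up to a finite time $T$, and
\[
\frac{c}{T-t}\le\|v(t)\|_{L^\infty}^2\le\frac{C}{T-t}.
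\]
In particular, neither system has a small data global existence theorem in this class.

The singularity is produced by many scales acting together. Each scale is too weak to deform itself appreciably, but it adds to the strain felt by all smaller scales. That strain amplifies $v$ on the smaller scales, which then add to the strain in their turn. For the accumulated strain $\Sigma$ this leads to Liouville's equation
\[
\Sigma_{ms}=n\,e^{-2\Sigma/n},\qquad m=|x|^{-\alpha},
\]
where $s$ is the time remaining before blowup, $\alpha$ is small, and $n=4/(2-\sigma)$. When $\sigma=1$, convection cancels half of the exponential growth due to stretching, and the remaining half is enough. To pass from the model to (\ref{eq-b})--(\ref{eq-v}), we prescribe $v$ at the blowup time, transport it backward, solve for $b$ forward, and find a fixed point.

We should say plainly what is not proved. The theorem does not decide the regularity of the Navier-Stokes equations, because it uses the absence of swirl diffusion in an essential way. It also leaves open the case of smooth data for $\sigma=1$. For $\sigma=-1$ some roughness is necessary, since Lei \cite{Lei} proved global regularity for $H^2$ data of this form with $v_0/r$ bounded.

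Let us describe the closest earlier work. For the fully viscous equations, decay of $\Gamma$ at the axis implies regularity. H\"older decay suffices \cite{CFZ}, and so does logarithmic decay \cite{LZ,Wei,Pal}. Our solutions satisfy $|\Gamma|\le Cr^{1-\alpha/2}$ up to the blowup time, so these criteria fail without swirl diffusion. Hou, Shi and Wang \cite{HSW} proved blowup for partially viscous models in which convection is dropped and special boundary conditions are imposed. Hou \cite{Hou} has computed nearly singular solutions of related equations with a reduced swirl viscosity. The recent construction of Navier-Stokes singularities \cite{OAI,LR} needs an external force and is not axisymmetric. We know of no earlier proof of blowup for (\ref{eq-b})--(\ref{eq-v}) with either sign.

The method owes a good deal to work on the Euler equations. The splitting of the velocity gradient in Theorem 1 is of the type introduced by Kiselev and \v Sver\'ak \cite{KS}. The use of a small H\"older exponent to reduce the dynamics to a solvable model is due to Elgindi \cite{E}; see also \cite{CH,EP}. Singularities driven by the strain of outer scales, and constructed from the blowup time backward, appear in the work of C\'ordoba, Mart\'{\i}nez-Zoroa and Zheng \cite{CMZ}; see \cite{BC} for a recent multiscale result. Here the strain is instead the viscous response to a transported stress.

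Section 2 derives the 1D model. Section 3 solves it and studies transport by velocity fields close to its solution. Section 4 shows that the transported swirl reproduces the model strain. Section 5 constructs the singular solutions. The appendices contain a kernel estimate and the proof of uniqueness.

\section{Derivation of the 1D Model}

For $x=(x',z)\in\R^3$ we write
\[
r=|x'|,\qquad R=|x|,\qquad \xi=|z|/r,\qquad \A=\operatorname{diag}(-\tfrac12,-\tfrac12,1).
\]
Matrices are measured in the operator norm. We set
\[
V=ve_\theta,\qquad G=v^2,\qquad \cT=V\otimes V,
\]
so that $(G/r)e_r=-\dv\cT$.

Let $\epsilon>0$. If $(b,v)$ solves (\ref{eq-v}) and
\begin{equation}
\epsilon(b_t+b\cdot\nabla b)+\nabla p=\Delta b-\sigma\dv\cT,\qquad\dv b=0\label{eq-eps}
\end{equation}
for $0\le t<1$, then
\begin{equation}
\big(\epsilon\,b(x,\epsilon t),\ \sqrt\epsilon\,v(x,\epsilon t)\big)\label{rescale}
\end{equation}
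solves (\ref{eq-b})--(\ref{eq-v}) for $0\le t<1/\epsilon$. We work with (\ref{eq-eps}) and put $s=1-t$.

For small $\epsilon$ we expect $b$ to be close to $\sigma\cS[G]$, where
\[
\cS[G]=-(-\Delta)^{-1}\PP\dv\cT
\]
is the Stokes velocity and $\PP$ is the Leray projection. The gradient of $\cS[G]$ is described by the kernel
\[
k(\xi)=\frac{2\xi^2-1}{(1+\xi^2)^{5/2}}=-\frac{d}{d\xi}\,\frac{\xi}{(1+\xi^2)^{3/2}}.
\]
For $G$ axisymmetric and even in $z$, regarded as a function of $(R,\xi)$, let
\[
L[G](R)=\frac12\int_R^\infty\!\!\int_0^\infty G(\rho,\xi)\,k(\xi)\,d\xi\,\frac{d\rho}{\rho}.
\]

\head{Theorem 1.} {\it Let $A(R)>0$ satisfy $|RA'|\le A/2$. Let $G$ be axisymmetric, even in $z$ and compactly supported, and assume that
\[
|\cT(x)|+R^{1/10}[\cT]_{C^{1/10}(B(x,R/2))}\le A(R)\qquad\text{for all }x\ne0.
\]
Then $|\nabla\cS[G](x)-L[G](R)\,\A|\le CA(R)$ for all $x\neq0$, with an absolute constant $C$.}

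\vspace{0.1in}
The proof is in Appendix A. Thus, if $G$ is spread over many scales, $\nabla\cS[G]$ is close to a pure strain whose strength depends only on $R$.

The rest of this section is motivation and is not used as a proof. Suppose that $\nabla b=\sigma S(R,t)\A$, and neglect the change of $R^\alpha$ along trajectories. Put $\Sigma=\int_t^1S\,dt'$. Between the times $t$ and $1$, a particle has its $r$ multiplied by $e^{-\sigma\Sigma/2}$ and its $z$ by $e^{\sigma\Sigma}$. By (\ref{eq-v}), its value of $G$ is multiplied by $e^\Sigma$. Define
\[
n=\frac4{2-\sigma}\in\Big\{4,\frac43\Big\},\qquad
\kappa=\frac12\int_0^\infty\xi^{1/3}k\,d\xi=\frac16\int_0^\infty\frac{\xi^{1/3}\,d\xi}{(1+\xi^2)^{3/2}}>0 .
\]
If $G=(n\alpha/\kappa)R^{-\alpha}\xi^{1/3}$ at time $1$, then at time $t$ it is this same function multiplied by $e^{-\Sigma+\sigma\Sigma/2}=e^{-2\Sigma/n}$. The requirement $S=L[G]$ gives the 1D model
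\begin{equation}
-RS_R=n\alpha R^{-\alpha}e^{-2\Sigma/n},\qquad \Sigma_t=-S,\qquad\Sigma|_{t=1}=0,\qquad S|_{R=\infty}=0.\label{model}
\end{equation}

\section{Properties of the Model Equation}

\subsection{The explicit solution}

From now on we use the functions
\[
S=\frac{n}{s+R^\alpha},\qquad\lambda=\log(1+sR^{-\alpha}),\qquad\mu=1-e^{-\lambda}=\frac{s}{s+R^\alpha}.
\]
One checks that $S$ and $\Sigma=n\lambda$ solve (\ref{model}). The corresponding profile is
\begin{equation}
G_*=\frac{n\alpha}\kappa R^{-\alpha}\xi^{1/3}e^{-2\lambda}=\frac{\xi^{1/3}}{\kappa}(-RS_R),\qquad\text{and}\qquad L[G_*]=S.\label{Gstar}
\end{equation}
We record that
\begin{equation}
S=\frac{n\mu}s=nR^{-\alpha}e^{-\lambda},\qquad\lambda_t=-\frac Sn,\qquad
|RS_R|\le\alpha S,\qquad|R\mu_R|\le|R\lambda_R|\le\alpha.\label{slow}
\end{equation}

\subsection{The Lagrangian flow}

We shall choose parameters in the order $\eta_0,K,\delta,H,\alpha,R_0,M,\epsilon$. They always satisfy
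\[
0<\delta\le\eta_0\le\tfrac1{100},\qquad K\ge1,\qquad 0<\alpha\le\eta_0e^{-K},\qquad H,R_0,M\ge2.
\]
The constants in $C$ and $O(\cdot)$ are absolute, and $C_H$ depends only on $H$. Put
\[
\eta=\eta(\mu)=\eta_0e^{K(\mu-1)},\qquad E=\eta\lambda+\delta.
\]
Then $\alpha\le\eta\le\eta_0$. We fix $\eta_0$ once and for all. It is taken small enough for the absorptions below, and so that each of the finitely many terms $O(E)$ that occur satisfies
\begin{equation}
|O(E)|\le\lambda/100+1.\label{OE}
\end{equation}

Let $\K$ be the set of continuous, divergence-free fields $b=b^re_r+b^ze_z$ on $\R^3\times[0,1]$, axisymmetric with $b^r$ even and $b^z$ odd in $z$, such that
\begin{align}
&|\nabla b-\sigma S\A|\le\eta S+\delta t^{-1/2}\quad\text{a.e. in }x,&&0<t<1,\label{K1}\\
&b(t)\in L^6,\qquad\|\nabla b(t)\|_{L^2}+\|\nabla b(t)\|_{L^4}\le M,&&0\le t\le1.\label{K2}
\end{align}
The tolerance $\eta$ increases with $\mu$. This reflects the fact that the strain at $(R,t)$ is determined by larger scales and later times, where $\mu$ is smaller.

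Take smooth cutoffs $0\le\chi,\phi\le1$ such that $\chi=1$ on $[1/H,H]$, $\operatorname{supp}\chi\subset[1/(2H),2H]$, $\phi=1$ on $[0,1]$, and $\phi=0$ on $[2,\infty)$. The swirl at the blowup time will be
\[
v_1=(n\alpha/\kappa)^{1/2}R^{-\alpha/2}\xi^{1/6}\chi(\xi)\phi(R/R_0).
\]
Given $b\in\K$, let $X(\tau)$ be its trajectory with $X(t)=x$, and put $Y=X(1)$. We write $r_Y,z_Y,\xi_Y$ for the coordinates of $Y$. The solution of (\ref{eq-v}) with final value $v_1$ is
\begin{equation}
v(x,t)=v_1(Y)\,(r_Y/r)^\sigma,\label{defv}
\end{equation}
with $v=0$ on the axis.

\head{Theorem 2.} {\it Let $b\in\K$, $0\le t<1$ and $x\neq0$. Then $X(\tau)$ stays in a compact subset of $\R^3\setminus\{0\}$ for $t\le\tau\le1$, uniformly in $b$ and locally uniformly in $x$. With $\lambda$ and $E$ evaluated at $(x,t)$, we have
\begin{equation}
r_Y=r\,e^{-\sigma n\lambda/2+O(E)},\qquad z_Y=z\,e^{\sigma n\lambda+O(E)}.\label{flow}
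\end{equation}
The field $V$ defined by (\ref{defv}) is supported in $|x|\le CR_0$, is locally Lipschitz away from the origin, and satisfies
\begin{align}
G&=G_*\,e^{O(E)}\chi(\xi_Y)^2\phi(|Y|/R_0)^2,\label{Gform}\\
|V|&\le C_H\sqrt\alpha\,R^{-\alpha/2}e^{-(n/2-1/100)\lambda},\label{Vsup}\\
R|\nabla V|&\le C_H\sqrt\alpha\,R^{-\alpha/2}e^{(n+1/100)\lambda}.\label{Vgrad}
\end{align}}

\head{Proof.} For $0<t<1$ the field $b(\cdot,t)$ is Lipschitz, and the right side of (\ref{K1}) is continuous for $x\neq0$. Hence (\ref{K1}) may be integrated along every segment.

The quotient $b^r/r$ is the $\theta\theta$ entry of $\nabla b$. The quotient $b^z/z$ is the mean of $\partial_zb^z$ over the points $(x',az)$, $0<a<1$. The distance of such a point from the origin lies between $aR$ and $R$. By (\ref{slow}), the value of $S$ there lies between $S(R)$ and $a^{-\alpha}S(R)$. The value of $\eta S$ there is at most $a^{-(K+1)\alpha}\le a^{-1/2}$ times its value at $R$. Since $\alpha\le\eta$, we obtain
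\begin{equation}
\Big|\frac{b^r}r+\frac{\sigma S}2\Big|+\Big|\frac{b^z}z-\sigma S\Big|\le C\eta S+2\delta t^{-1/2}.\label{quot}
\end{equation}

Now evaluate $\lambda$, $S$ and $\eta$ along the trajectory. By (\ref{quot}), $|\frac{d}{d\tau}\log|X||\le C(S+\delta\tau^{-1/2})$. So (\ref{slow}) gives
\begin{equation}
\Big|\frac{d\lambda}{d\tau}+\frac Sn\Big|\le C\alpha(S+\delta\tau^{-1/2}).\label{dlam}
\end{equation}
As $\alpha$ is small, it follows that
\[
\lambda(\tau)\le\lambda(t)+C\alpha\delta,\qquad\int_t^\tau S\le C(\lambda(t)+\delta).
\]
The second bound keeps $|X|$ bounded above and below up to $\tau=1$. In particular $\lambda(1)=0$. The first bound gives $\eta(\tau)\le e^{CK\alpha\delta}\eta(t)\le C\eta(t)$. Integrating (\ref{dlam}), we find
\begin{equation}
\int_t^1S\,d\tau=n\lambda(t)+O(E),\qquad\int_t^1(\eta S+\delta\tau^{-1/2})\,d\tau=O(E).\label{ints}
\end{equation}
Together with (\ref{quot}), this proves (\ref{flow}).

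The largest eigenvalue of $\sigma\A$ is $(3+\sigma)/4$. Comparing two trajectories and letting their starting points coalesce, we deduce from (\ref{K1}) and (\ref{ints}) that $Y$ is locally Lipschitz in $x\neq0$, with
\begin{equation}
|\nabla Y|\le e^{(3+\sigma)n\lambda/4+O(E)}.\label{dY}
\end{equation}

From (\ref{flow}) and $\alpha\lambda\le E$ we get
\begin{equation}
\xi_Y=\xi e^{3\sigma n\lambda/2+O(E)},\qquad|Y|^\alpha=R^\alpha e^{O(E)},\qquad(r_Y/r)^\sigma=e^{-n\lambda/2+O(E)}.\label{three}
\end{equation}
Since $n(1-\sigma/2)=2$, these relations give (\ref{Gform}). Since $\xi_Y\le2H$ on the support, they also give (\ref{Vsup}). For $R\ge1$ we have $\lambda\le\log2$, so $|Y|$ is comparable to $R$. This proves the statement about the support. The first relation in (\ref{three}) also shows that $v$ vanishes near every point of the axis other than the origin.

Finally, write $v=F(Y)r^{-\sigma}$ with $F=r^\sigma v_1$. We have $|\nabla F|\le C_H\sqrt\alpha R^{-\alpha/2}r^{\sigma-1}$. By (\ref{dY}) and (\ref{three}), on the support of $V$,
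\[
r|\nabla V|\le C_H\sqrt\alpha R^{-\alpha/2}e^{O(E)}\times\begin{cases}e^{n\lambda},&\sigma=1,\\ e^{-n\lambda/2},&\sigma=-1,\end{cases}
\]
and
\[
\frac Rr\le1+\xi\le C_He^{O(E)}\times\begin{cases}1,&\sigma=1,\\ e^{3n\lambda/2},&\sigma=-1.\end{cases}
\]
Multiplying these bounds and using (\ref{OE}), we obtain (\ref{Vgrad}). This proves Theorem 2.

\head{Remark 1.} For $t<1$, (\ref{Vsup}) shows that $V$ tends to zero at the origin, although $v_1$ is unbounded there. This happens because $n>1$, and it is the reason the initial data will be H\"older continuous.

\section{Stability of the Model Strain}

We now show that the swirl transported by any $b\in\K$ generates the model strain, with half of the permitted error.

\head{Theorem 3.} {\it There are absolute constants $K,\delta,H$ and $\alpha_0>0$ with the following property. If $\alpha\le\alpha_0$ and $R_0$ is large enough in terms of $\alpha$, then for every $M$, every $b\in\K$ and $0\le t<1$,
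\begin{equation}
|\nabla\cS[G]-S\A|\le\tfrac12\eta S+\tfrac12\delta\qquad\text{for }x\ne0.\label{half}
\end{equation}}

\head{Proof.} By (\ref{Vsup}) and (\ref{Vgrad}),
\[
|\cT|\le C_H\alpha R^{-\alpha}e^{-(n-1/50)\lambda},\qquad R|\nabla\cT|\le C_H\alpha R^{-\alpha}e^{(n/2+1/50)\lambda}.
\]
The oscillation of $\lambda$ on $B(x,R/2)$ is at most $C\alpha$. Interpolating with weights $9/10$ and $1/10$ produces the exponent $-\frac{17}{20}n+\frac1{50}$, which is less than $-1$ because $n\ge4/3$. Since $R^{-\alpha}e^{-\lambda}=S/n$, Theorem 1 applies with $A=C_H\alpha S$. It gives
\begin{equation}
|\nabla\cS[G]-L[G]\A|\le C_H\alpha S.\label{loc}
\end{equation}

It remains to compare $L[G]$ with $L[G_*]=S$. By (\ref{Gform}),
\[
|G-G_*|\le G_*\Big\{(e^{CE}-1)+\mathbf 1_{\{\xi_Y\notin[1/H,H]\}}+\mathbf 1_{\{|Y|>R_0\}}\Big\}.
\]
Accordingly $|L[G]-S|\le I+II+III$. We denote by $\mu'$ and $\lambda'=-\log(1-\mu')$ the values of $\mu$ and $\lambda$ at the radius of integration $\rho$. By (\ref{Gstar}) and $S=n\mu/s$, the measure $G_*\,d\rho/\rho$ on $\rho>R$ becomes
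\[
\frac{\xi^{1/3}}\kappa\,\frac S\mu\,d\mu'\qquad\text{on }0<\mu'<\mu.
\]
Note also that $\xi^{1/3}|k(\xi)|$ is integrable.

\head{Estimate for the $I$-term.} By (\ref{OE}) and $\lambda'\le C\mu'(1-\mu')^{-1/5}$,
\[
e^{CE}-1\le CEe^{CE}\le C\big(\eta(\mu')\mu'+\delta\big)(1-\mu')^{-1/4}.
\]
We use $\mu'\le\mu$, the identity $\eta(\mu')=\eta(\mu)e^{-K(\mu-\mu')}$, and the Cauchy-Schwarz inequality. This gives
\[
I\le CS\Big(\eta(\mu)\int_0^\mu\frac{e^{-K(\mu-\mu')}}{(1-\mu')^{1/4}}\,d\mu'+\delta\Big)\le C\big(K^{-1/2}\eta+\delta\big)S.
\]

\head{Estimate for the $II$-term.} By (\ref{three}), $|\log(\xi_Y/\xi)|\le7\lambda'+1$. Let $H$ be large, and suppose first that $\lambda'\le\frac1{20}\log H$. Then $\xi_Y\notin[1/H,H]$ forces $\xi\notin[H^{-1/2},H^{1/2}]$. The integral of $\xi^{1/3}|k|$ over these $\xi$ is at most $CH^{-1/2}$. The remaining values of $\mu'$ lie in an interval of length $H^{-1/20}$, and they occur only if $\mu\ge1/2$. Hence
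\[
II\le CH^{-1/20}S.
\]

\head{Estimate for the $III$-term.} By (\ref{flow}), $|Y|\le C\rho(1+\rho^{-\alpha})^5\le C(1+\rho)$. For large $R_0$, the condition $|Y|>R_0$ therefore forces $\rho\ge R_0/C$. By (\ref{Gstar}),
\[
III\le CS(R_0/C,t)\le CR_0^{-\alpha}.
\]

Collecting these estimates and (\ref{loc}), we have
\[
|\nabla\cS[G]-S\A|\le\big(CK^{-1/2}\eta+C\delta+CH^{-1/20}+C_H\alpha\big)S+CR_0^{-\alpha}.
\]
Fix $K$ so that $CK^{-1/2}\le1/8$. Next fix $\delta$, $H$ and $\alpha_0$, in this order, so that each of $C\delta$, $CH^{-1/20}$ and $C_H\alpha_0$ is at most $\eta_0e^{-K}/8$. Finally take $R_0$ so large that $CR_0^{-\alpha}\le\delta/2$. This proves Theorem 3.

\section{Construction of a family of singular solutions}

We say that $(b,v)$ is a {\it Lipschitz solution} of (\ref{eq-b})--(\ref{eq-v}) on $[0,T)$ if the following hold. The field $b$ is axisymmetric without swirl and belongs to
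\[
L^\infty(0,T';L^2)\cap L^2(0,T';H^1)\cap L^1(0,T';W^{1,\infty})\qquad\text{for all }T'<T.
\]
Equation (\ref{eq-b}) holds in the sense of distributions, and $r^\sigma v$ is constant along the trajectories of $b$ off the axis.

\head{Theorem 4.} {\it Let $\sigma=\pm1$ and $n=4/(2-\sigma)$. For every sufficiently small $\alpha>0$ there are $\epsilon_0>0$ and $C_\alpha\ge1$ such that the following holds with $\beta=\alpha/16$. For each $0<\epsilon\le\epsilon_0$ there is an axisymmetric field $V_0=v_0e_\theta$, smooth in $\R^3\setminus\{0\}$ and supported in $|x|\le C_\alpha$, with
\[
\|V_0\|_{C^\beta}+\|V_0\|_{H^1}\le C_\alpha\sqrt\epsilon,
\]
for which (\ref{eq-b})--(\ref{eq-v}) with $b(0)=0$, $v(0)=v_0$ has a unique Lipschitz solution on $[0,T)$, $T=1/\epsilon$. This solution has the following properties.

(i) On each interval $[0,T']$ with $T'<T$, the field $b$ is bounded in $C^{1,\beta}$ and $V=ve_\theta$ is bounded in $C^\beta$. Both are smooth in $x$ away from the origin.

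(ii) The solution blows up at time $T$:
\[
\frac{C_\alpha^{-1}}{T-t}\le\|v(t)\|_{L^\infty}^2\le\frac{C_\alpha}{T-t},\qquad0\le t<T.
\]
For $t$ close to $T$, we also have $|(T-t)\nabla b(0,t)-\sigma n\A|\le n/50$.

(iii) Up to time $T$, the field $b$ stays bounded in $H^1\cap L^\infty$, and $|v|\le C_\alpha\sqrt\epsilon\,|x|^{-\alpha/2}$.}

\head{Proof.} We construct a solution of (\ref{eq-eps}), (\ref{eq-v}) on $[0,1)$ and then apply (\ref{rescale}). Uniqueness is proved in Appendix B. The parameters up to $R_0$ are those of Theorem 3. In this proof the constants $C'$ may depend on them, but not on $M$ or $\epsilon$.

\head{Part I. Existence.}

\vspace{0.05in}
The set $\K$ is convex, and it is closed under locally uniform convergence on $\R^3\times[0,1]$. To see that it is not empty, consider
\[
b_*=\tfrac\sigma2\operatorname{curl}\big[\phi(R/R_0)\,S\,z\,(-x_2,x_1,0)\big].
\]
Since $|RS_R|+|R^2S_{RR}|\le C\alpha S$, we have
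\[
|\nabla b_*-\sigma S\A|\le C\alpha S+CR_0^{-\alpha}.
\]
Thus $b_*$ satisfies (\ref{K1}), after decreasing $\alpha_0$ and increasing $R_0$ if necessary. It has compact support and $|\nabla b_*|\le CR^{-\alpha}$. Hence $b_*\in\K$ once $M$ is large.

For $b\in\K$, define $v$ by (\ref{defv}) and set
\begin{equation}
\Phi(b)(t)=-\int_0^te^{(t-\tau)\Delta/\epsilon}\,\PP\big(\sigma\epsilon^{-1}\dv\cT+b\cdot\nabla b\big)(\tau)\,d\tau.\label{Phi}
\end{equation}
This field is divergence-free and has the symmetries required in $\K$. A fixed point of $\Phi$ solves (\ref{eq-eps}), (\ref{eq-v}) with $b(0)=0$.

Put $B=\sigma\cS[G]$. By Theorem 2,
\begin{equation}
|\cT|\le C'|x|^{-\alpha}\mathbf 1_{\{|x|\le CR_0\}}.\label{dom}
\end{equation}
The Calder\'on-Zygmund and Sobolev inequalities give
\[
\|B\|_{L^2}+\|\nabla B\|_{L^2}+\|\nabla B\|_{L^4}\le M_0,
\]
where $M_0$ does not depend on $M$ or $\epsilon$. We fix $M\ge2M_0+1$, large enough that $b_*\in\K$.

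Since $b\cdot\nabla e_\theta=0$, equation (\ref{eq-v}) implies
\[
\cT_t=-\dv(b\otimes\cT)-2\sigma\frac{b^r}r\cT.
\]
By (\ref{K2}), $\|b\|_{L^\infty}\le CM$ and $\|b^r/r\|_{L^4}\le M$. Hence $b\otimes\cT$ is bounded by $C'M$ in $L^2\cap L^4$, and $(b^r/r)\cT$ is bounded by $C'M$ in $L^{6/5}\cap L^{12/7}$. The field $B_t$ is obtained from these two terms by operators of order $0$ and $-1$ respectively. Therefore $F=B_t+\PP(b\cdot\nabla b)$ satisfies
\[
\|F(t)\|_{L^2}+\|F(t)\|_{L^4}\le C'M^2.
\]
We have $\sigma\PP\dv\cT=\Delta B$, so an integration by parts in $\tau$ turns (\ref{Phi}) into
\begin{equation}
\Phi(b)(t)=B(t)-e^{t\Delta/\epsilon}B(0)-\int_0^te^{(t-\tau)\Delta/\epsilon}F(\tau)\,d\tau.\label{Phi2}
\end{equation}
The usual heat kernel estimates now give
\begin{align*}
&\|\nabla\Phi(b)\|_{L^2}+\|\nabla\Phi(b)\|_{L^4}\le2M_0+C'\epsilon^{1/2}M^2,\\
&\|\nabla\Phi(b)-\nabla B\|_{L^\infty}\le C(\epsilon/t)^{3/8}M_0+C'\epsilon^{7/8}M^2.
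\end{align*}
For $\epsilon\le\epsilon_0$, the first bound is at most $M$ and the second is at most $\frac12\delta t^{-1/2}$. Together with (\ref{half}), this shows that $\Phi(b)$ satisfies (\ref{K1}) and the gradient bound in (\ref{K2}).

By (\ref{Phi2}), $\Phi(b)$ is also bounded in $L^2$, hence in $H^1\cap W^{1,4}$. By (\ref{Phi}), its time derivative is bounded in $H^{-1}$ by a constant depending on $\epsilon$. Thus $\Phi(\K)$ is bounded and equicontinuous on compact sets. It is therefore a relatively compact subset of $\K$.

Next, let $b_j\to b$ in $\K$. By Theorem 2, the trajectories from a given $(x,t)$ with $x\ne0$ stay in a fixed annulus. On this annulus the Lipschitz constants of the $b_j$ have a common bound which is integrable on $(0,1)$. So the trajectories converge, and $\cT_j\to\cT$ pointwise. By (\ref{dom}) the convergence also holds in $L^2(\R^3\times(0,1))$. Moreover $b_j\cdot\nabla b_j\to b\cdot\nabla b$ weakly in this space. Hence $\Phi(b_j)\to\Phi(b)$ in the sense of distributions, and by compactness locally uniformly.

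The Schauder-Tychonoff theorem now provides a fixed point $b\in\K$.

\head{Part II. Regularity.}

\vspace{0.05in}
We have $n/2-1/100\ge5/8$ and $e^{-\lambda}\le R^\alpha/s$. So (\ref{Vsup}) and (\ref{Vgrad}) give
\[
|V|\le C's^{-5/8}R^{\alpha/8},\qquad|\nabla V|\le C'R^{-1-6\alpha}\qquad\text{for }R\le1.
\]
On the rest of its support, $V$ is uniformly Lipschitz. If $|x-y|\le R/2$ and $R\le1$, interpolation yields
\[
|V(x)-V(y)|\le C's^{-5/8}R^{\alpha(1-\beta)/8-(1+6\alpha)\beta}|x-y|^\beta.
\]
The power of $R$ is positive for $\beta=\alpha/16$ and small $\alpha$. For more distant pairs of points, the bound on $|V|$ suffices. Hence
\[
\|V(t)\|_{C^\beta}\le C's^{-5/8},\qquad\|V(t)\|_{H^1}\le C'.
\]
At $t=0$, after (\ref{rescale}), these are the stated bounds on the data.

We use the Schauder estimate for the heat equation (see \cite[Chapters 2 and 3]{BCD}). On a bounded time interval, for $j\ge0$, the map
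\[
f\mapsto\int_0^te^{(t-\tau)\Delta}\PP\dv f\,d\tau
\]
is bounded from $L^\infty_t(C^{j,\beta}\cap L^2)$ to $L^\infty_tC^{j+1,\beta}$. The field $b$ is bounded in $L^2\cap C^{1/4}$. Applying the estimate to (\ref{Phi}) with $j=0$, we see that $b$ is bounded in $C^{1,\beta}$ on $[0,t_1]$ for every $t_1<1$. In particular, we have a Lipschitz solution.

Smoothness away from the origin follows by induction. Suppose that $V$ and $b$ are bounded in $C^{j,\beta}_{\rm loc}(\R^3\setminus\{0\})$ uniformly in $t\in[0,1)$. This is true for $j=0$. Near a point $x\ne0$, split the tensors $\cT$ and $b\otimes b$ in (\ref{Phi}) with a cutoff. The near part contributes a $C^{j+1,\beta}$ field, by the Schauder estimate. The far part contributes a smooth field, because the derivatives of order $i$ of the kernel of $e^{t\Delta}\PP$ are bounded by $C_i(|x|+\sqrt t)^{-3-i}$. So $b$ is bounded in $C^{j+1,\beta}_{\rm loc}(\R^3\setminus\{0\})$. The trajectories avoid the origin, so the same is true of $Y$, and then of $V$ by (\ref{defv}). This proves (i).

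\head{Part III. Blowup.}

\vspace{0.05in}
By (\ref{Vsup}),
\[
G\le C'R^{-\alpha}e^{-\lambda}=\frac{C'}{s+R^\alpha}.
\]
This gives the upper bound in (ii) and the bound on $v$ in (iii). The bound on $b$ in (iii) was obtained in Part I.

For the lower bound, take a point with $R^\alpha=s$ and $\xi=1$. There $\lambda=\log2$, so $\xi_Y\in[1/H,H]$ and $|Y|\le R_0$, as $H$ and $R_0$ are large. By (\ref{Gform}), $G\ge\alpha/(Cs)$ at this point.

Finally, $\nabla b$ is continuous in $x$, and letting $x\to0$ in (\ref{K1}) gives
\[
|s\nabla b(0,t)-\sigma n\A|\le\eta_0n+\delta st^{-1/2}.
\]
Under (\ref{rescale}), $s$ becomes $\epsilon(T-t)$, while $G$ and $\nabla b$ are multiplied by $\epsilon$. This proves (ii) and completes the proof of Theorem 4.

\head{Remark 2.} For $\sigma=1$, part (iii) shows that $|\Gamma|\le Cr^{1-\alpha/2}$ and that the full velocity is bounded in $L^4$ up to time $T$. Either bound would imply regularity for the fully viscous equations.

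\vspace{0.25in}
\centerline{\bf\large Appendix A.}
\vspace{0.1in}

In this appendix we prove Theorem 1. The Stokes fundamental solution is
\[
\mathcal E_{ij}(x)=\frac1{8\pi}\Big(\frac{\delta_{ij}}{|x|}+\frac{x_ix_j}{|x|^3}\Big).
\]
Hence $\nabla\cS[G]$ is the sum of a constant linear function of $\cT$ and a singular integral of $\cT$. The kernel is smooth away from the origin, is homogeneous of degree $-3$, and has mean zero on spheres.

Fix $x\neq0$ and write $G=G_1+G_2$, where $G_1=G\,\mathbf 1_{\{|y|>2R\}}$. The assumption on $A$ gives
\[
A(\rho)\le A(R)\max\{\rho/R,\,R/\rho\}^{1/2}.
\]

We first consider $G_2$. The local term and the principal value over $B(x,R/2)$ are at most $CA(R)$, by the H\"older bound. Outside this ball the kernel is at most $CR^{-3}$, and $\int_{|y|\le2R}A(|y|)\,dy\le CR^3A(R)$. Thus $|\nabla\cS[G_2](x)|\le CA(R)$.

For $G_1$ we have
\[
|\nabla\cS[G_1](x)-\nabla\cS[G_1](0)|\le C\int_{|y|>2R}\frac{R\,A(|y|)}{|y|^4}\,dy\le CA(R).
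\]
The field $\cS[G_1]$ is divergence-free and axisymmetric without swirl. So its gradient at the origin is $\A$ times the $zz$ entry. The force is $(G_1/r)e_r$, and $\sum_j\mathcal E_{3j}(e_r)_j=rz/(8\pi|y|^3)$, where $r,z$ are now the coordinates of $y$. The $zz$ entry is therefore
\[
-\frac1{8\pi}\int\frac{G_1}r\,\partial_z\frac{rz}{|y|^3}\,dy=\frac1{8\pi}\int G_1\,\frac{3z^2-|y|^2}{|y|^5}\,dy=L[G](2R).
\]
In the last step we used spherical coordinates with $|z|/|y|=\xi(1+\xi^2)^{-1/2}$. Since $|L[G](2R)-L[G](R)|\le CA(R)$, Theorem 1 follows.

\vspace{0.25in}
\centerline{\bf\large Appendix B.}
\vspace{0.1in}

In this appendix we prove the uniqueness asserted in Theorem 4. Let $(b_1,v^{(1)})$ and $(b_2,v^{(2)})$ be Lipschitz solutions with the data of that theorem. We work on an interval $[0,T']$ and allow constants to depend on both solutions. Since $V_0$ is H\"older continuous and vanishes on the axis, we have $|v_0|\le Cr^\beta$.

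Let $X_1,X_2$ be the two flows starting at time $0$. They preserve volume and the angle $\theta$. They change $r$ by at most a bounded factor, because $|b_i^r|/r\le|\nabla b_i|$. Put
\[
w=b_1-b_2,\qquad D=X_1-X_2,\qquad N(t)=\|v_0^2D/r\|_{L^2}.
\]
We have $|D_t|\le\|\nabla b_2\|_{L^\infty}|D|+|w(X_1)|$. The function $r^{2\beta-1}$ belongs to $L^q_{\rm loc}(\R^2)$ for some $q>2$. The Sobolev inequality in each horizontal plane therefore gives $\|v_0^2\,w(X_1)/r\|_{L^2}\le C\|w\|_{H^1}$. Hence
\begin{equation}
N'\le\|\nabla b_2\|_{L^\infty}N+C\|w\|_{H^1},\qquad N(0)=0.\label{N}
\end{equation}

By (\ref{eq-v}),
\[
\int\frac{(v^{(i)})^2}r\,w^r\,dx=\int v_0^2\,r^{2\sigma}\,\big[w^rr^{-1-2\sigma}\big](X_i)\,dx.
\]
Let $h$ be the Hardy-Littlewood maximal function of $|\nabla w|$. Almost everywhere we have $|w^r|/r\le h$ and $|w(x)-w(y)|\le C|x-y|\,(h(x)+h(y))$. The difference of the two integrals is therefore at most
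\[
C\int\frac{v_0^2|D|}r\big(h(X_1)+h(X_2)\big)\,dx\le CN\|\nabla w\|_{L^2}.
\]
The energy estimate for $w$ then reads
\[
\frac12\frac d{dt}\|w\|_{L^2}^2+\|\nabla w\|_{L^2}^2\le\|\nabla b_2\|_{L^\infty}\|w\|_{L^2}^2+CN\|\nabla w\|_{L^2}.
\]
We add (\ref{N}) multiplied by $N$ and absorb the terms containing $\|\nabla w\|_{L^2}$. This gives
\[
\frac d{dt}\big(\|w\|_{L^2}^2+N^2\big)\le C\big(1+\|\nabla b_2\|_{L^\infty}\big)\big(\|w\|_{L^2}^2+N^2\big).
\]
By Gronwall's inequality, $w=0$. The two flows then coincide, and so do $v^{(1)}$ and $v^{(2)}$.

\end{document}
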